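\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{url,paralist}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rate}{rate}
\DeclareMathOperator{\Index}{Index}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{The ideal-valued index in complex cobordism,\\
and the asymptotic Borsuk--Ulam problem for finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent For every finite group $G$ and all representations $V$ and $W$ we determine, up to an error $o(n)$, the least $m$ for which there is a $G$-map
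\[
S(V^{\oplus n})\ \longrightarrow\ S(W^{\oplus m}).
\]
The answer is an explicit maximum over the cyclic subquotients of $G$ of prime power order. We also solve the corresponding problem for $n$-dimensional free $G$-complexes, which gives an asymptotically sharp Dold theorem for all finite groups. Both formulas come from a completeness theorem for the Fadell--Husseini index: for join powers of any finite $G$-complex, the indexes of the abelian subquotients of $G$, taken in complex cobordism, are asymptotically the only obstructions to an equivariant map. As a consequence, the Borsuk--Ulam function of $G$ grows linearly if and only if $G$ is an abelian $p$-group, and in that case we compute its slope.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The Borsuk--Ulam problem for a finite group}

Let $G$ be a finite group. Representations are real, orthogonal and finite-dimensional unless they are called complex. For a representation $W$ we write $S(W)$ for the unit sphere, $mW$ for the sum of $m$ copies, and $W_\C$ for the complexification.

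Let $X$ be a finite $G$-CW complex and $X^{*n}$ its $n$-fold join. By elementary obstruction theory, $X^{*n}$ admits a $G$-map to some sphere $S(mW)$ if and only if
\begin{equation}\label{eq:iso}
X^H=\emptyset\quad\text{for every subgroup $H$ with } W^H=0 .
\end{equation}
We assume \eqref{eq:iso} throughout. Let $\mu(n)$ be the least $m$ for which there is a $G$-map $X^{*n}\to S(mW)$. Joining maps shows that $\mu$ is subadditive, so we can define
\[
\rate_G(X,W):=\lim_{n\to\infty}\frac{\mu(n)}{n}=\inf_{n}\frac{\mu(n)}{n}.
\]
The bound $\mu(n)\ge n\cdot\rate_G(X,W)$ is a Borsuk--Ulam theorem valid for all $n$, and its constant is the best possible.

\begin{problem}\label{problem}
Determine $\rate_G(X,W)$.
\end{problem}

Two cases are basic to the configuration space/test map method. For $X=S(V)$ we have $X^{*n}=S(nV)$, and the problem asks for the Borsuk--Ulam theorem of $G$. For $X=G$ it asks for the theorem of Dold \cite{Dold}. Indeed, $G^{*n}$ maps to every $(n-2)$-connected $G$-space, and every free $G$-complex of dimension less than $n$ maps to $G^{*n}$.

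For elementary abelian $p$-groups both cases are settled by ordinary cohomology \cite{FH,Bartsch93,Volovikov}. These are the only finite groups for which a map $S(V)\to S(W)$ with $W^G=0$ always forces $\dim V\le\dim W$, by work of Nagasaki \cite{Nagasaki}. For cyclic $p$-groups there are linear lower bounds from $K$-theory and cobordism, due to Munkholm \cite{Munkholm}, Munkholm and Nakaoka \cite{MN}, and Bartsch \cite{Bartsch90}. Matching constructions for $\Z_4$ and $\Z_{p^2}$ were given by Stolz \cite{Stolz} and Meyer \cite{Meyer}; see \cite{BHZ} for recent stable calculations for cyclic $p$-groups. For general $G$, Bartsch \cite{Bartsch92} introduced the \emph{Borsuk--Ulam function}
\[
b_G(n)=\min\{\dim W \mid W^G=0,\ \text{there is a $G$-map } S(V)\to S(W)\text{ with }\dim V\ge n\}.
\]
He proved that it is unbounded exactly when $G$ is a $p$-group. The proof rests on the Segal conjecture and gives no rate of growth. To our knowledge, it has not been known whether the growth is linear.

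Blagojevi\'c and Ziegler \cite{BZ} met this problem for the dihedral group $D_8$ in their work on Gr\"unbaum's mass partition problem. They computed the relevant Fadell--Husseini indexes with $\mathbb F_2$ and $\Z$ coefficients. On their join configuration space, which is a representation sphere, the index gave no obstruction. On the product of spheres it gave nothing beyond an abelian subgroup. Two general questions arise from this. What replaces the dimension inequality when the action is not free? Does a nonabelian group carry much more information than its abelian pieces, information that ordinary cohomology fails to see? We answer both questions asymptotically, for all finite groups.

\subsection{Statement of the main result}

A \emph{subquotient} of $G$ is a group $K/H$ with $H\lhd K\le G$. It acts on $X^H$ and on $W^H$. The trivial group counts as a $p$-group. We need two numerical invariants.

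\begin{compactitem}
\item For a cyclic subquotient $K/H$ put
\begin{equation}\label{eq:lambda}
\lambda_{K/H}(W):=\sum_{gH\in K/H}\dim W^{\langle H,g\rangle}=\sum_{\chi\subset W^H_\C}\frac{|K/H|}{\ord\chi}.
\end{equation}
Here and below, a sum over $\chi\subset U$ runs over the characters occurring in $U$, with multiplicity.
\item Let $K$ be an abelian $p$-group with character group $\widehat K$, and let $1\neq\chi\in\widehat K$. Define $\ell_K(\chi)$ to be the number of $\psi\in\widehat K$ that are not $p$-th powers and satisfy $\psi^{p^i}=\chi$ for some $i\ge0$. Equivalently,
\begin{equation}\label{eq:ell}
\ell_K(\chi)=1\ \text{ if $\chi$ is not a $p$-th power},\qquad \ell_K(\chi)=\sum_{\psi^p=\chi}\ell_K(\psi)\ \text{ otherwise}.
\end{equation}
\end{compactitem}

\begin{theorem}\label{Th:Main}
Let $G$ be a finite group and $W\ne0$ a representation of $G$.
\begin{compactenum}[\rm(A)]
\item Spheres: Let $V$ be a representation with $V^H=0$ whenever $W^H=0$. Then
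\[
\rate_G(S(V),W)=\max_{K/H}\ \frac{\lambda_{K/H}(V)}{\lambda_{K/H}(W)},
\]
where $K/H$ runs over the cyclic subquotients of prime power order with $W^K=0$ and $W^H\neq0$.
\item Free complexes:
\[
\rate_G(G,W)=\max_{K}\ \Big(\sum_{\chi\subset W_\C|_K}\ell_K(\chi)\Big)^{-1},
\]
where $K$ runs over the abelian subgroups of prime power order with $W^K=0$.
\end{compactenum}
In both parts an empty maximum is $0$.
\end{theorem}

Theorem \ref{Th:Main} is deduced from a result about arbitrary $X$. For a finite group $A$ and an $A$-space $Z$, the Fadell--Husseini index in complex cobordism is the ideal
\[
\Index_{A}Z:=\ker\big(\MU^*(\mathrm BA)\longrightarrow \MU^*(\mathrm EA\times_AZ)\big).
\]
It contains the Euler class $e(U)$ of a complex representation $U$ whenever there is an $A$-map $Z\to S(U)$. Since $W_\C\cong 2W$, the lower bound that the index provides for Problem \ref{problem} is
\[
\rate^{\MU}_A(X,W):=\inf\Big\{\frac{2m}{n}\ \Big|\ m,n\ge1,\ e(W_\C)^m\in\Index_AX^{*n}\Big\}.
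\]

\begin{theorem}\label{Th:Index}
For every finite group $G$, finite $G$-CW complex $X$ and representation $W$ satisfying \eqref{eq:iso},
\[
\rate_G(X,W)=\max_{K/H}\ \rate^{\MU}_{K/H}(X^H,W^H),
\]
where $K/H$ runs over the abelian subquotients of prime power order.
\end{theorem}

In particular, $\rate_G(X,W)$ is the largest of the numbers $\rate_{K/H}(X^H,W^H)$ for these subquotients. To first order, no obstruction theory gains anything from the nonabelian structure of $G$.

\begin{remark}
We give no explicit bound on the error $\mu(n)-n\cdot\rate_G(X,W)=o(n)$. It is unbounded in general, as one sees by comparing Corollary \ref{Cor:BU}(B) with Bartsch's theorem.
\end{remark}

\subsection{Proof overview}

The lower bounds come from Euler classes. The one in Theorem \ref{Th:Main}(A) is the classical $K$-theory argument \cite{AT,Bartsch90}. The main task is to construct equivariant maps. We start from the vanishing of Euler classes in cobordism on the abelian subquotients and pass
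\begin{compactitem}
\item from abelian subgroups to $p$-groups, using flag manifolds as in \cite{HKR,MNN} (Section \ref{Sec:Index}),
\item from cobordism to stable cohomotopy on free complexes, using the Hopkins--Smith form of the nilpotence theorem (Section \ref{Sec:Free}),
\item from free complexes to all orbit types (Section \ref{Sec:Strata}), and
\item from stable null-homotopies to actual maps (Section \ref{Sec:Desusp}).
\end{compactitem}

The first three steps each involve a filtration with some number $s$ of layers. The obvious argument multiplies the number of copies of $W$ by $s$, which destroys the constant. On a join power, Lemma \ref{Lem:Diag} adds $s-1$ instead. The count behind it is the one in the product inequality for Lusternik--Schnirelmann category. In the second step $s$ must grow with $n$, and the nilpotence theorem allows $s=o(n)$. The idea of killing an Euler class with a vanishing line goes back to the cyclic cases \cite{Stolz,Meyer}.

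The explicit formulas are obtained in Sections \ref{Sec:Abelian}--\ref{Sec:Dold}. They rest on one inequality for the valuations of torsion points of a formal group, a form of Drinfeld's divisor condition \cite{Drinfeld}.

\subsection{Evaluation of the bounds}

\subsubsection{The Borsuk--Ulam function}

\begin{corollary}\label{Cor:BU}
Let $G$ be a nontrivial finite group.
\begin{compactenum}[\rm(A)]
\item If $G$ is an abelian $p$-group, put $c(G)=\max_{\chi\ne1}\ell_G(\chi)$. Then $b_G(n)\ge n/c(G)$ for all $n$, and $b_G(n)=n/c(G)+o(n)$.
\item For every other group, $b_G(n)=o(n)$.
\end{compactenum}
\end{corollary}

\begin{proof}
Let $Q$ be the regular representation with its trivial summand removed. Then $Q^K=0$ only for $K=G$.

(A) The cyclic quotients of $G$ correspond to the cyclic subgroups $C\le\widehat G$; write $\lambda_C$ for the invariant \eqref{eq:lambda}. The nontrivial characters that are not $p$-th powers are the generators of the maximal cyclic subgroups. A cyclic subgroup $C$ containing $\chi\ne1$ has exactly $|C|/\ord\chi$ generators $\psi$ with $\psi^{p^i}=\chi$ for some $i$. Hence $\ell_G(\chi)$ is the sum of $|C|/\ord\chi$ over the maximal cyclic subgroups $C\ni\chi$.

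A map $S(V)\to S(W)$ with $W^G=0$ gives $\lambda_C(V)\le\lambda_C(W)$ for all $C$, by Theorem \ref{Th:Main}(A). Summing over the maximal $C$ yields
\[
\dim V\le\sum_{\chi\subset V_\C}\ell_G(\chi)\le\sum_{\chi\subset W_\C}\ell_G(\chi)\le c(G)\dim W .
\]
Conversely, choose $\chi$ with $\ell_G(\chi)=c(G)$. Let $W_0$ be the real representation underlying $\chi$, and let $V_0$ underlie the sum of the characters counted by $\ell_G(\chi)$. The count above shows $\lambda_C(V_0)\le\lambda_C(W_0)$ for every $C$. Thus $\rate_G(S(NV_0),NW_0\oplus Q)\le1$ for every $N$, and
\[
\limsup_n\frac{b_G(n)}n\le\frac{2N+|G|-1}{2N\,c(G)} .
\]
Let $N$ tend to infinity.

(B) There is an irreducible complex representation $V$ that factors through no cyclic quotient $G/H$ of prime power order. Then $V^H=0$ for all such $H$, so $\rate_G(S(V),Q)=0$.
\end{proof}

For example, $c((\Z_{p^k})^r)=p^{r(k-1)}$ and $c(\Z_4\times\Z_2)=4$.

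Theorem \ref{Th:Main}(B) for $W=Q$ has a similar meaning. A $G$-map $Z\to S(mQ)$ exists if and only if some continuous map $Z\to\mathbb R^m$ is constant on no orbit. For $Z=G^{*n}$ the least such $m$ is $n/\sum_{\chi\ne1}\ell_G(\chi)+o(n)$ if $G$ is an abelian $p$-group, and it is $o(n)$ otherwise.

\subsubsection{The dihedral group}

We use the notation of \cite{BZ}. Let $V=V_{+-}\oplus V_{-+}$ be the two-dimensional irreducible representation of $D_8$. Let $U_2$ and $V_{--}$ be the sign representations whose kernels are the two subgroups $\Z_2\times\Z_2$, and put $R_4=V\oplus V_{--}$.

Suppose that $W$ contains $U_2\oplus V_{--}$. Then $W^K=0$ is possible only for $K=\Z_4$ and $K=D_8$. Among their cyclic quotients $K/H$, only $\Z_4/1$ has $V^H\ne0$. For this quotient $\lambda(V)=\lambda(U_2)=\lambda(V_{--})=2$. Theorem \ref{Th:Main}(A) gives:
\[
\begin{array}{c|ccc}
W & U_2\oplus V_{--} & U_2\oplus R_4 & U_2\oplus V_{--}\oplus(U_2\otimes V_{--})\\ \hline
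\rate_{D_8}(S(V),W) & 1/2 & 1/3 & 0
\end{array}
\]
In all three cases the $\mathbb F_2$-index of $S(W)$ is zero. The first entry puts into context Bartsch's map $S(10V)\to S(8(U_2\oplus V_{--}))$, quoted in \cite{BZ} from \cite{Bartsch93}: the ratio $8/10$ can be brought arbitrarily close to $1/2$, and never below it.

The join scheme of \cite{BZ} has a single copy of $U_2$ and many copies of $R_4$, so it lies outside the linear regime studied here. We claim no new bound for the mass partition problem; for recent progress on it see \cite{Soberon,Frick}.

\section{Joins and stable Euler classes}\label{Sec:Joins}

\subsection{Stable Euler classes}

We work with $G$-spectra indexed on the trivial universe \cite{LMS}. Ordinary spectra carry the trivial action. A map from a finite based $G$-complex to a based $G$-space is stably null exactly when it becomes $G$-nullhomotopic after finitely many ordinary suspensions.

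For a $G$-space $Z$ let $\widetilde Z$ be the cofiber of $Z_+\to S^0$. Then $\widetilde{Z*Z'}=\widetilde Z\wedge\widetilde{Z'}$, and $\widetilde{S(W)}$ is the one-point compactification $S^W$. For a $G$-spectrum $R$ with a map $S^0\to R$, the \emph{stable Euler class} is the composite
\[
\eps(Z,W;R):\ Z_+\longrightarrow S^0\longrightarrow S^W\wedge R .
\]
We omit $R$ when it is the sphere spectrum. If this class vanishes, it still vanishes when $W$ is enlarged or $Z$ is replaced by a $G$-space that maps to $Z$.

For a family $\F$ of subgroups, $\widetilde{\mathrm E\F}$ has contractible $K$-fixed points for $K\in\F$, and its $K$-fixed points are $S^0$ otherwise. Both $\MU$ and $\widetilde{\mathrm E\F}$ have a unital multiplication up to homotopy.

\begin{lemma}\label{Lem:Ring}
Let $R$ have a unital multiplication, and let $y:S^0\to Y$ be a based $G$-map. If the composite $Z_+\to S^0\to Y\wedge R$ is null, then so is $\mathrm{id}\wedge y:Z_+\wedge R\to Z_+\wedge R\wedge Y$.
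\end{lemma}

\begin{proof}
Up to the order of the factors, $\mathrm{id}\wedge y$ is the composite
\[
Z_+\wedge R\to Z_+\wedge Z_+\wedge R\to Z_+\wedge(Y\wedge R)\wedge R\to Z_+\wedge Y\wedge R
\]
of the diagonal, the given null map, and the multiplication.
\end{proof}

\subsection{Filtrations of a join power}

A filtration \emph{with $s$ layers} of a $G$-CW spectrum $M$ is a chain of subcomplexes $*=M_0\subset\dots\subset M_s=M$. Its layers are the quotients $M_q/M_{q-1}$.

\begin{lemma}\label{Lem:Diag}
Let $N=n+s-1$, and let $M^0\to M^1\to\dots\to M^N$ be filtration preserving maps of $G$-CW spectra with $s$ layers each. Suppose that all the induced maps of layers become null after smashing with $X_+$. Then
\[
(X^{*n})_+\wedge M^0\longrightarrow (X^{*n})_+\wedge M^N
\]
is null.
\end{lemma}

\begin{proof}
The subcomplexes $X^{*i}$ filter $(X^{*n})_+$ with $n$ layers $\widetilde X^{\wedge(i-1)}\wedge X_+$. Give $P^t=(X^{*n})_+\wedge M^t$ the product filtration. It has $N$ layers, each a finite wedge of spectra
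\[
\widetilde X^{\wedge(i-1)}\wedge X_+\wedge M^t_q/M^t_{q-1}
\]
with $i+q$ fixed. By hypothesis, $P^t\to P^{t+1}$ is null on every layer.

We claim that $P^0\to P^t$ factors up to homotopy through $P^t_{N-t}$. This holds for $t=0$. For the inductive step, the composite $P^t_{N-t}\to P^{t+1}_{N-t}\to P^{t+1}_{N-t}/P^{t+1}_{N-t-1}$ is null, so the first map factors through $P^{t+1}_{N-t-1}$. The case $t=N$ is the lemma.
\end{proof}

\subsection{From stable to unstable maps}\label{Sec:Desusp}

The dimension of $X^{*n}$ may be far outside the stable range of $S(mW)$. We get around this by joining both spaces with a large sphere, which can then be used repeatedly.

\begin{lemma}\label{Lem:Desusp}
If $\eps(X^{*n},mW)=0$, then $\rate_G(X,W)\le m/n$.
\end{lemma}

\begin{proof}
Put $X_0=X^{*n}$, choose $q\ge\dim X_0+3$, and let
\[
X'=X_0*S(qW),\qquad W'=(m+q)W .
\]
The hypothesis says that $S^0\to S^{mW}$ factors stably through $\widetilde{X_0}$. Smashing with $S^{qW}$ shows that $S^0\to S^{W'}$ factors stably through $\widetilde{X'}$. Thus $\eps(X',W')$ becomes null after some number $t$ of suspensions.

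Let $P$ be the space of paths in $\Omega^t\Sigma^tS^{W'}$ from the image of $0\in S^{W'}$ to the base point. The null-homotopy is a $G$-map $X'\to P$. There is also a $G$-map $S(W')\to P$, which sends a unit vector to the ray through it.

Let $H$ have a fixed point in $X'$. Then $W^H\neq0$ by \eqref{eq:iso}. With $b=\dim (W')^H$, the map $S(W')^H\to P^H$ is equivalent to the suspension map $S^{b-1}\to\Omega^{t+1}S^{b+t}$. It is $(2b-3)$-connected by Freudenthal's theorem, while
\[
\dim (X')^H\le\dim X_0+q\dim W^H\le 2b-3 .
\]
Induction over the equivariant cells \cite[Section II.2]{tD} therefore lifts $X'\to P$, up to homotopy, to a $G$-map
\[
X_0*S(qW)\longrightarrow S(qW)*S(mW).
\]
Apply this map $k$ times, each time joined with an identity map. The result is a $G$-map $X_0^{*k}*S(qW)\to S((q+km)W)$. Hence $\mu(kn)\le q+km$ for all $k$.
\end{proof}

\section{The Fadell--Husseini index in complex cobordism}\label{Sec:Index}

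Let $\Gamma$ be a finite group and $W$ a complex representation of $\Gamma$. We use three standard facts.
\begin{compactitem}
\item By the Thom isomorphism, $e(W)\in\Index_\Gamma Z$ if and only if $\eps(Z\times\mathrm E\Gamma,W;\MU)=0$.
\item By the relative cup product, $\Index_\Gamma Z\cdot\Index_\Gamma Z'\subseteq\Index_\Gamma(Z*Z')$.
\item Let $F$ be the manifold of complete flags in a complex representation. By the projective bundle theorem, $\Index_\Gamma(Z\times F)=\Index_\Gamma Z$.
\end{compactitem}

\begin{proposition}\label{Prop:Flag}
Suppose that $e(W)\in\Index_AX$ for every abelian subgroup $A\le\Gamma$. Then there is a constant $c$ such that $e(W)^{n+c}\in\Index_\Gamma X^{*n}$ for all $n$.
\end{proposition}

\begin{proof}
Let $F$ be the flag manifold of a faithful unitary representation, and put $c=\dim F$. It is a finite $\Gamma$-CW complex. Its isotropy groups lie in maximal tori of the unitary group, so they are abelian. Filter
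\[
M^t=(F\times\mathrm E\Gamma)_+\wedge\MU\wedge S^{tW}
\]
by the skeleta of $F$, and let $M^t\to M^{t+1}$ be induced by $S^0\to S^W$. There are $c+1$ layers. They are wedges of suspensions of spectra $(\Gamma/A\times\mathrm E\Gamma)_+\wedge\MU\wedge S^{tW}$ with $A$ abelian.

The hypothesis says that $\eps(X\times\Gamma/A\times\mathrm E\Gamma,W;\MU)=0$. By Lemma \ref{Lem:Ring}, the maps of layers become null after smashing with $X_+$. Lemma \ref{Lem:Diag} now gives $e(W)^{n+c}\in\Index_\Gamma(X^{*n}\times F)=\Index_\Gamma X^{*n}$.
\end{proof}

\section{The stable Euler class on free complexes}\label{Sec:Free}

Let $I$ be the fiber of the unit map from the sphere spectrum to $\MU$. We use the following form of the nilpotence theorem \cite{DHS}, due to Hopkins and Smith. It says that the Adams--Novikov spectral sequence has a vanishing curve of slope zero, uniformly for all connective spectra. See \cite[Section 3]{Mathew} and \cite[Appendix B]{BHS}, and compare \cite{HPS}.

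\begin{theorem}[Hopkins--Smith]\label{Th:HS}
For every prime $p$ and every $\delta>0$ there is a $t_0$ with the following property. For all $t\ge t_0$, all $s\ge\delta t$ and every connective spectrum $D$, the map
$\pi_t(I^{\wedge s}\wedge D)_{(p)}\to\pi_t(D)_{(p)}$ is zero.
\end{theorem}

In this section we prove that on free complexes whose dimension is linear in $n$, stable cohomotopy is asymptotically no stronger than cobordism.

\begin{proposition}\label{Prop:Free}
Let $\Gamma$ be a finite group, $X$ a finite $\Gamma$-complex and $W$ a complex representation. Suppose that $e(W)\in\Index_AX$ for all abelian subgroups $A$ of prime power order. Let $\sigma>1$ and $B>0$. Then for all sufficiently large $n$,
\[
\eps(X^{*n}\times J,\lceil\sigma n\rceil W)=0
\]
for every finite free $\Gamma$-complex $J$ with $\dim J\le Bn$.
\end{proposition}

\begin{proof}
Put $Z=X^{*n}\times J$ and $m=\lceil\sigma n\rceil$. Let $D$ be the spectrum of $\Gamma$-maps $Z_+\to S^{mW}$. Since $Z$ is finite and free, $\Sigma^{\dim Z}D$ is connective. For every ordinary spectrum $T$, the group $\pi_0(T\wedge D)$ consists of the stable $\Gamma$-maps $Z_+\to S^{mW}\wedge T$.

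\emph{Reduction to $p$-groups.} The group $\pi_0D$ is a twisted stable cohomotopy group of the finite complex $Z/\Gamma$. After localization at $p$, restriction to a Sylow $p$-subgroup is injective. Indeed, its composite with the transfer acts on the $E_2$-term of the Atiyah--Hirzebruch spectral sequence as multiplication by the index of the subgroup. The restriction of our class to the trivial group is zero, because the hypothesis for $A=1$ says that $W\neq0$ or $X=\emptyset$. So only the finitely many primes dividing $|\Gamma|$ matter. We may assume that $\Gamma$ is a $p$-group and prove that the class vanishes $p$-locally.

\emph{The Adams--Novikov filtration.} By Proposition \ref{Prop:Flag} there are $n_0,m_0$ and $\delta>0$ with
\[
(1+\delta)m_0<\sigma n_0\qquad\text{and}\qquad e(W)^{m_0}\in\Index_\Gamma X^{*n_0}.
\]
Put $i=\lceil n/n_0\rceil$ and $s=\lceil\delta i\rceil$. The cofiber $T_s$ of $I^{\wedge s}\to S^0$ has a filtration with the $s$ layers $I^{\wedge q}\wedge\MU$, $0\le q<s$. This filters the spectra
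\[
M^t=J_+\wedge T_s\wedge S^{tm_0W}.
\]
Since $J$ maps to $\mathrm E\Gamma$, we have $\eps(X^{*n_0}\times J,m_0W;\MU)=0$. By Lemma \ref{Lem:Ring}, the maps $M^t\to M^{t+1}$ become null on the layers after smashing with $(X^{*n_0})_+$. Lemma \ref{Lem:Diag} gives
\[
\eps\big(X^{*in_0}\times J,\,(i+s-1)m_0W;\,T_s\big)=0 .
\]
We have $in_0\ge n$, and $(i+s-1)m_0\le(1+\delta)im_0\le m$ for large $n$. Hence $\eps(Z,mW;T_s)=0$. This means that $\eps(Z,mW)\in\pi_0D$ comes from $\pi_0(I^{\wedge s}\wedge D)$.

\emph{Vanishing.} Let $t=\lceil(\dim X+1+B)n\rceil$, so that $t\ge\dim Z$. The spectrum $\Sigma^tD$ is connective, our class lies in $\pi_t\Sigma^tD$, and $s/t$ is bounded below by a positive constant independent of $n$ and $J$. By Theorem \ref{Th:HS}, the class vanishes $p$-locally for large $n$.
\end{proof}

\section{$\rate_G(X,W)$}\label{Sec:Strata}

In this section we prove Theorem \ref{Th:Index}. The main step is an induction over the orbit types.

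\begin{proposition}\label{Prop:Strata}
Let $W$ be complex. Suppose that $e(W^H)\in\Index_{K/H}X^H$ for all abelian subquotients $K/H$ of prime power order. Then for every family $\F$ of subgroups of $G$,
\[
\inf\big\{m/n \mid \eps(X^{*n},mW;\widetilde{\mathrm E\F})=0\big\}\le1 .
\]
\end{proposition}

\begin{proof}
If $\F$ contains all subgroups, then $\widetilde{\mathrm E\F}$ is contractible and there is nothing to prove. Assume the claim for $\F$, and let $\F'$ arise from $\F$ by removing the conjugacy class of a maximal member $H$. We prove the claim for $\F'$.

Write $E=\widetilde{\mathrm E\F'}$ and $J_b=(G/H)^{*b}$, with $J_0=\emptyset$. Comparing fixed points shows that
\[
\widetilde{\mathrm E\F}\simeq\operatorname{colim}_b\ \widetilde{J_b}\wedge E .
\]
Fix $\sigma>1$ and an integer $j\ge1$.

\emph{The larger orbit types.} By the inductive assumption and compactness, there are $n_0,m_0,c\ge1$ with $m_0<\sigma n_0$ and $\eps(X^{*n_0},m_0W;\widetilde{J_c}\wedge E)=0$. For $k\ge1$ put
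\[
n=kn_0,\qquad m=\lceil\sigma n\rceil\ge km_0,\qquad b=kc .
\]
Apply Lemma \ref{Lem:Ring} with $Y=S^{m_0W}\wedge\widetilde{J_c}$ and $R=E$, and then Lemma \ref{Lem:Diag} to the spectra $E\wedge Y^{\wedge t}$ with a single layer. This gives
\begin{equation}\label{eq:upper}
\eps(X^{*n},mW;\widetilde{J_b}\wedge E)=0 .
\end{equation}

\emph{The orbit type of $H$.} We claim that for large $k$,
\begin{equation}\label{eq:lower}
\eps(X^{*n}\times J_{(j+1)b},mW;E)=0 .
\end{equation}
Let $Z=X^{*n}\times J_{(j+1)b}$ and $\Gamma=N_G(H)/H$. Then
\[
Z^H=(X^H)^{*n}\times\Gamma^{*(j+1)b},
\]
and the second factor is a free $\Gamma$-complex of dimension less than $n\cdot(j+1)c/n_0$. By Proposition \ref{Prop:Free}, for large $k$ the map $Z^H_+\to S^{mW^H}=(S^{mW}\wedge E)^H$ is $\Gamma$-nullhomotopic after finitely many suspensions.

Every isotropy group of $Z$ is conjugate to $H$ or lies in $\F'$. The points of the first kind form the subcomplex $G\times_{N_G(H)}Z^H$, over which the null-homotopy extends by equivariance. It extends over all other cells, because the target has contractible fixed points for the groups in $\F'$. This proves \eqref{eq:lower}.

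\emph{Combining the two.} Let $\mathrm CJ$ denote the cone on $J$, a point if $J$ is empty. For $0\le t\le j+1$ put
\[
M^t=(\mathrm CJ_{tb})_+\wedge S^{tmW}\wedge E ,
\]
filtered by the base of the cone. The two layers are
\[
(J_{tb})_+\wedge S^{tmW}\wedge E\qquad\text{and}\qquad\widetilde{J_{tb}}\wedge S^{tmW}\wedge E .
\]
The inclusions $J_{tb}\subset J_{(t+1)b}$ and the map $S^0\to S^{mW}$ define filtered maps $M^t\to M^{t+1}$.

Smash these with $(X^{*n})_+$. On the first layer the map becomes null by \eqref{eq:lower} and Lemma \ref{Lem:Ring}. On the second layer the map is the identity smashed with $S^0\to\widetilde{J_b}\wedge S^{mW}$, so it becomes null by \eqref{eq:upper} and Lemma \ref{Lem:Ring}. Now apply Lemma \ref{Lem:Diag} to the $j$-fold join of $X^{*n}$, with $s=2$. Since cones are equivariantly contractible, we obtain
\[
\eps(X^{*jn},(j+1)mW;E)=0 .
\]
As $k\to\infty$, the ratio $(j+1)m/jn$ tends to $\sigma(j+1)/j$. This is arbitrarily close to $1$ for suitable $\sigma$ and $j$.
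\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Index}]
A $G$-map $X^{*n}\to S(mW_\C)$ restricts to a $K/H$-map $(X^H)^{*n}\to S(mW_\C^H)$. This proves the inequality ``$\ge$''.

Let $\rho$ be larger than the right hand side. There are finitely many subquotients, and the index is multiplicative under joins. So there is one pair $m,n\ge1$ with $2m/n<\rho$ such that
\[
e(W^H_\C)^m\in\Index_{K/H}(X^H)^{*n}
\]
for all abelian subquotients of prime power order. Apply Proposition \ref{Prop:Strata} to $X^{*n}$ and $mW_\C$ with the empty family, for which $\widetilde{\mathrm E\F}=S^0$. By Lemma \ref{Lem:Desusp}, $\rate_G(X^{*n},2mW)\le1$. Thus $\rate_G(X,W)\le 2m/n<\rho$.
\end{proof}

\section{Euler classes of an abelian $p$-group}\label{Sec:Abelian}

Let $A$ be an abelian $p$-group and $R=\MU^{\mathrm{even}}(\mathrm BA)$. Let $\mathfrak m\subset R$ be the ideal generated by the Euler classes of the characters of $A$.

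We use the valuative criterion for integral dependence, which holds in every commutative ring \cite[Sections 1.1 and 6.8]{HS}. An element $x$ is integral over an ideal $\mathfrak a$ if and only if $\varphi(x)\in\varphi(\mathfrak a)\mathcal O$ for every homomorphism $\varphi$ to a valuation ring $\mathcal O$. An equation of integral dependence provides a constant $c$ with
\begin{equation}\label{eq:integral}
x^{k+c}\in\mathfrak a^k\qquad\text{for all }k .
\end{equation}

\subsection{Valuations}

Fix a homomorphism $\varphi:R\to\mathcal O$ to a valuation ring with valuation $v$. For a character $\chi$ put $v(\chi)=v(\varphi(e(\chi)))\ge0$.

\begin{lemma}\label{Lem:Val}
There is a subgroup $K\le A$ with the following properties.
\begin{compactenum}[\rm(A)]
\item The value $v(\chi)$ depends only on the subgroup of $\widehat K$ generated by $\chi|_K$. It is infinite exactly when $\chi|_K=1$.
\item For $1\ne\chi\in\widehat K$,
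\[
v(\chi)\ \ge\sum_{\psi\in\widehat K,\ \psi^p=\chi}v(\psi).
\]
\end{compactenum}
\end{lemma}

\begin{proof}
(A) The formal group law shows that
\begin{equation}\label{eq:unit}
e(\chi\psi)-e(\chi)\quad\text{is a unit multiple of}\quad e(\psi).
\end{equation}
Hence the characters with $\varphi(e(\chi))=0$ form a subgroup of $\widehat A$. Let $K$ be the intersection of their kernels. By \eqref{eq:unit}, $\chi\mapsto\varphi(e(\chi))$ induces an injective map $\widehat K\to\mathcal O$. Since $e(\chi)$ divides $e(\chi^i)$ for all $i$, the generators of a cyclic subgroup all have the same value.

(B) We may assume that $\chi$ has $p$-th roots $\psi_1,\dots,\psi_s$ in $\widehat K$. Extend all these characters to $A$ and put $t_l=e(\psi_l)$. Let $[p](T)$ be the $p$-series of the formal group law. The ring $R$ is complete in each degree for the skeletal filtration, so we can divide power series by $T-t_1$, $T-t_2$, and so on. This gives
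\[
[p](T)-e(\chi)=\sum_{i=0}^{s-1}f_i\prod_{l\le i}(T-t_l)+g(T)\prod_{l\le s}(T-t_l),\qquad f_i\in R,\quad g\in R[[T]] .
\]
At $T=t_l$ the left side is $e(\psi_l^p)-e(\chi)$, which $\varphi$ sends to zero. The elements $\varphi(t_l)$ are distinct and $\mathcal O$ is a domain. Substituting $T=t_1,\dots,t_s$ in turn therefore shows that all $\varphi(f_i)$ vanish. Substituting $T=0$ shows that $\varphi(t_1\cdots t_s)$ divides $\varphi(e(\chi))$.
\end{proof}

\subsection{Integral dependence}

\begin{proposition}\label{Prop:Integral}
Let $V$ and $W$ be representations of $A$.
\begin{compactenum}[\rm(A)]
\item Suppose that for every $K\le A$ with $W^K=0$ we have $V^K=0$, and $\lambda_{K/H}(V)\le\lambda_{K/H}(W)$ for all cyclic quotients $K/H$. Then $e(W_\C)$ is integral over the ideal $\langle e(V_\C)\rangle$.
\item Suppose that $L\ge1$ is an integer with $\sum_{\chi\subset W_\C|_K}\ell_K(\chi)\ge L$ for every $K\le A$ with $W^K=0$. Then $e(W_\C)$ is integral over $\mathfrak m^L$.
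\end{compactenum}
\end{proposition}

\begin{proof}
Fix $\varphi$, and let $K$ be as in Lemma \ref{Lem:Val}. If $W^K\neq0$, then $\varphi(e(W_\C))=0$ and there is nothing to check. So let $W^K=0$.

(A) For a nontrivial cyclic subgroup $C=\langle\chi\rangle\le\widehat K$ put
\[
c_C=v(\chi)-\sum_{\psi^p=\chi}v(\psi).
\]
By Lemma \ref{Lem:Val}, this is independent of the generator and nonnegative. Iterating the definition expresses $v(\chi)$ as the sum of $c_{\langle\psi\rangle}$ over all $\psi$ with $\psi^{p^i}=\chi$ for some $i\ge0$. A cyclic subgroup $C\ni\chi$ has $|C|/\ord\chi$ generators of this kind. Thus
\[
v(\chi)=\sum_{C\ni\chi}\frac{|C|}{\ord\chi}\,c_C\qquad(\chi\neq1).
\]
Each $C$ is the character group of a cyclic quotient $K/H_C$. By \eqref{eq:lambda}, every representation $U$ with $U^K=0$ satisfies
\[
v\big(\varphi(e(U_\C))\big)=\sum_C\lambda_{K/H_C}(U)\,c_C .
\]
Applying this to $V$ and $W$ shows that $\varphi(e(V_\C))$ divides $\varphi(e(W_\C))$.

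(B) Let $v_0$ be the least of the values $v(\chi)$. It is the valuation of the ideal $\varphi(\mathfrak m)\mathcal O$. By \eqref{eq:ell}, Lemma \ref{Lem:Val}(B) and descending induction on the order of $\chi$, we have $v(\chi)\ge\ell_K(\chi)v_0$ for $\chi\ne1$. Hence $v(\varphi(e(W_\C)))\ge Lv_0$.
\end{proof}

\section{$\rate_G(S(V),W)$}\label{Sec:Spheres}

This section proves Theorem \ref{Th:Main}(A). Let $\tau$ denote the maximum in its statement.

\subsection{The upper bound}

Choose positive integers $n,m$ with $m/n\ge\tau$. Let $A=K/H$ be an abelian subquotient of prime power order. The subquotients of $A$ are subquotients of $G$, so the $A$-representations $nV^H$ and $mW^H$ satisfy the hypothesis of Proposition \ref{Prop:Integral}(A). By \eqref{eq:integral} there is a constant $c$ with
\[
e(W^H_\C)^{m(k+c)}\in\big\langle e(V^H_\C)^{nk}\big\rangle\subseteq\Index_AS(V^H)^{*2nk}\qquad\text{for all }k .
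\]
Thus $\rate^{\MU}_A(S(V^H),W^H)\le m/n$. Theorem \ref{Th:Index} gives $\rate_G(S(V),W)\le\tau$.

\subsection{The lower bound}

Let $K/H$ be a cyclic $p$-group with generator $g$, and let $W^K=0$. Then $V^K=0$ as well. Given a $G$-map $S(nV)\to S(mW)$, join it with itself and take $H$-fixed points. This gives a $K/H$-map $S(nV^H_\C)\to S(mW^H_\C)$.

By the Gysin sequence in equivariant $K$-theory \cite{AT}, the Euler class of the source divides the Euler class of the target in the representation ring. Evaluating at $g$, we find that
\[
\prod_{\chi\subset V^H_\C}(1-\chi(g))^n\quad\text{divides}\quad\prod_{\chi\subset W^H_\C}(1-\chi(g))^m
\]
in a ring of cyclotomic integers. All characters here are nontrivial, and $1-\chi(g)$ has $p$-adic valuation $\frac{p}{(p-1)\ord\chi}$. By \eqref{eq:lambda}, $n\lambda_{K/H}(V)\le m\lambda_{K/H}(W)$. Hence $\rate_G(S(V),W)\ge\tau$.\qed

\section{$\rate_G(G,W)$}\label{Sec:Dold}

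This section proves Theorem \ref{Th:Main}(B). For an abelian $p$-subgroup $K$ with $W^K=0$ write
\[
L_K=\sum_{\chi\subset W_\C|_K}\ell_K(\chi).
\]

\subsection{The upper bound}

The space $X=G$ has $X^H=\emptyset$ for $H\ne1$. So only the abelian $p$-subgroups $A$ contribute in Theorem \ref{Th:Index}.

Let $L\ge1$ be an integer with $L\le L_K$ for all $K$ as above; if there is no such $K$, then $L$ is arbitrary. By Proposition \ref{Prop:Integral}(B) and \eqref{eq:integral}, $e(W_\C)^{k+c}\in\mathfrak m^{kL}$ for all $k$. The elements of $\mathfrak m^{kL}$ have skeletal filtration at least $2kL$, so they vanish on the $(2kL-1)$-dimensional complex $G^{*2kL}/A$. Therefore $\rate_A^{\MU}(G,W)\le1/L$, and $\rate_G(G,W)\le 1/L$.

\subsection{The lower bound}

Let $K$ be an abelian $p$-subgroup with $W^K=0$. Write $\widehat K=\langle\chi_1\rangle\oplus\dots\oplus\langle\chi_r\rangle$, where $r\ge1$ is the rank. Let $E$ be Morava $E$-theory of height $r$ at $p$. Put
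\[
\Lambda=E^0(\mathrm BK),\qquad x_i=e(\chi_i),\qquad\Delta=\prod_{\chi\ne1}e(\chi).
\]
The Noetherian ring $\Lambda$ classifies the homomorphisms from $\widehat K$ to the formal group of $E$ \cite{HKR}.

Let $\bar\Lambda$ be the quotient that classifies level structures. It is the largest quotient of $\Lambda$ over which $\prod_{\beta^p=1}(T-e(\beta))$ divides $[p](T)$. By Drinfeld \cite{Drinfeld} and Strickland \cite[Section 7]{Strickland}, $\bar\Lambda$ is a regular local ring with regular system of parameters $x_1,\dots,x_r$. Let $w$ be the order function of its maximal ideal, which is a valuation.

\begin{lemma}\label{Lem:Level}
\begin{compactenum}[\rm(A)]
\item The kernel of $\Lambda\to\bar\Lambda$ is annihilated by a power of $\Delta$.
\item For $\chi\ne1$ we have $w(e(\chi))=\ell_K(\chi)$.
\end{compactenum}
\end{lemma}

\begin{proof}
(A) Divide $[p](T)$ successively by the factors $T-e(\beta)$, as in Lemma \ref{Lem:Val}. The kernel is generated by the resulting coefficients $f_i$. The elements $e(\beta)$ are roots of $[p](T)$, and by \eqref{eq:unit} their differences become units when $\Delta$ is inverted. So the $f_i$ vanish in $\Lambda[\Delta^{-1}]$.

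(B) Modulo the square of the maximal ideal, $e(\chi_1^{a_1}\cdots\chi_r^{a_r})$ equals $\sum a_ix_i$. Thus $w(e(\chi))=1$ if $\chi$ is not a $p$-th power. The series $[p](T)$ has Weierstrass degree $p^r$, so over $\bar\Lambda$ it is a unit multiple of $\prod_{\beta^p=1}(T-e(\beta))$. Evaluate this at $T=e(\psi)$ and use \eqref{eq:unit}. We find that $e(\psi^p)$ is a unit multiple of $\prod_{\beta^p=1}e(\psi\beta)$. This is the recursion \eqref{eq:ell}.
\end{proof}

For $k_1,\dots,k_r\ge1$ consider $Z=S(k_1\chi_1)\times\dots\times S(k_r\chi_r)$. It is a free $K$-manifold of dimension $\sum(2k_i-1)$.

\begin{lemma}\label{Lem:Gysin}
There is a constant $c$, independent of the $k_i$, with the following property. If $f\in\Lambda$ maps to zero in $E^0(Z/K)$, then $\Delta^cf\in\langle x_1^{k_1},\dots,x_r^{k_r}\rangle$ in $\bar\Lambda$.
\end{lemma}

\begin{proof}
Call a $\Lambda$-module \emph{small} if it is annihilated by a power of $\Delta$ that does not depend on the $k_i$. Let $Z_j$ be the product of the first $j$ spheres, and let $M_j=E^*(\mathrm EK\times_KZ_j)$, graded modulo $2$. Let $\Lambda_j$ and $\bar\Lambda_j$ be the quotients of $\Lambda$ and $\bar\Lambda$ by $x_1^{k_1},\dots,x_j^{k_j}$. The surjection $\Lambda_j\to\bar\Lambda_j$ has small kernel, by Lemma \ref{Lem:Level}(A).

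We show by induction that $\Lambda_j\to M_j$ has small kernel and cokernel. For $j=0$ it is an isomorphism. Multiplication by $x=x_j^{k_j}$ is injective on $\bar\Lambda_{j-1}$. Hence its kernel is small on $\Lambda_{j-1}$, and by induction also on $M_{j-1}$. The Gysin sequence
\[
0\longrightarrow M_{j-1}/xM_{j-1}\longrightarrow M_j\longrightarrow\ker(x:M_{j-1}\to M_{j-1})\longrightarrow0
\]
completes the inductive step. The case $j=r$ gives the lemma.
\end{proof}

Now suppose that there is a $G$-map $G^{*n}\to S(mW_\C)$. Put $f=e(W_\C)^m$. By Lemma \ref{Lem:Level}(B),
\[
N:=w(\Delta^cf)=c\,w(\Delta)+mL_K .
\]
Choose a monomial $x_1^{a_1}\cdots x_r^{a_r}$ that occurs in the leading form of $\Delta^cf$, and put $k_i=a_i+1$. Since the $x_i$ are a regular system of parameters, $\Delta^cf\notin\langle x_1^{k_1},\dots,x_r^{k_r}\rangle$ in $\bar\Lambda$. By Lemma \ref{Lem:Gysin}, $f$ is nonzero in $E^0(Z/K)$. So there is no $K$-map $Z\to S(mW_\C)$, and therefore none from $Z$ to $G^{*n}$.

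The complex $Z$ is free of dimension $2N+r$, and $G^{*n}$ is $(n-2)$-connected. It follows that
\[
n\le 2N+r=2mL_K+2c\,w(\Delta)+r .
\]
Since $mW_\C\cong2mW$, this gives $\rate_G(G,W)\ge1/L_K$. The proof of Theorem \ref{Th:Main} is complete.\qed

\end{document}
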